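\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
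\newcommand{\cY}{\mathcal Y}
\newcommand{\loc}{\mathrm{loc}}

\title[Threshold manifold for critical gKdV under optimal decay]{The threshold manifold for the critical gKdV equation: optimal decay, higher regularity and two-sided dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the mass critical gKdV equation, Martel, Merle, Nakanishi and Rapha\"el found a $C^1$ hypersurface of $H^1\cap L^2(x_+^{10}dx)$ through the soliton, which separates blow up at the rate $1/(T-t)$ from the exit regime. We prove that this picture holds with the weight $x_+^2$ and fails for every weight $o(x_+^2)$. On a neighborhood independent of $m$, the hypersurface is of class $C^{m-1,1}$ for the weight $x_+^m$, for each integer $m\ge2$. We also show that all nine combinations of past and future behavior occur for Schwartz data arbitrarily close to the soliton.
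\end{abstract}

\maketitle

\section{Introduction}

\subsection{General setting}
This paper concerns the flow of
\begin{equation}\label{kdv}
u_t+(u_{xx}+u^5)_x=0,\qquad u(0)=u_0\in H^1(\R),
\end{equation}
near the soliton $Q(x-t)$, where $Q(x)=3^{1/4}\cosh^{-1/2}(2x)$. By \cite{KPV,KPV2}, the solution is defined on a maximal interval $[0,T_+)$. It conserves the mass $\int u^2$ and the energy $E(u)=\frac12\int u_x^2-\frac16\int u^6$. Put
\[
f_{\la,\si}(x)=\la^{-\frac12}f\Big(\frac{x-\si}\la\Big),\quad
\mathcal Q=\{Q_{\la,\si}:\la>0,\ \si\in\R\},\quad
\mathcal T_{\al^*}=\{u\in H^1:\operatorname{dist}_{L^2}(u,\mathcal Q)<\al^*\}.
\]
Following \cite{MMR1,MMNR}, we distinguish three mutually exclusive regimes.

\smallskip\noindent(Blow up) The solution stays in $\mathcal T_{\al^*}$, $T_+<\infty$, and $\|u_x(t)\|_{L^2}\sim\frac{\|Q'\|_{L^2}}{\ell_0(T_+-t)}$ as $t\to T_+$, for some $\ell_0>0$.

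\smallskip\noindent(Soliton) The solution stays in $\mathcal T_{\al^*}$, $T_+=\infty$, and there are $\la_\infty>0$, $\si(t)\sim t/\la_\infty^2$ and $w_\infty\in H^1$ such that $\|u(t)-Q_{\la_\infty,\si(t)}-e^{-t\p_x^3}w_\infty\|_{H^1}\to0$ as $t\to\infty$.

\smallskip\noindent(Exit) The solution is outside $\mathcal T_{\al^*}$ at some time in $(0,T_+)$.

\smallskip
Let $X_m$ be the space defined by the norm $\|f\|_{X_m}^2=\|f\|_{H^1}^2+\int_0^\infty x^mf^2$. In the next statement, the trichotomy is due to Martel, Merle and Rapha\"el, and the manifold to Martel, Merle, Nakanishi and Rapha\"el.

\begin{theorem}[\cite{MMR1,MMNR}]\label{th:old}
Let $0<\al_0\ll\al^*\ll1$. On the set of $\ga$ with $\int\ga Q=0$, $\|\ga\|_{H^1}<\al_0$ and $\int_0^\infty x^{10}\ga^2<1$, there is a function $A$, of class $C^1$ in $X_{10}$, with the following property. For $|a|\les\al_0$, the data $(1+a)Q+\ga$ lead to {\rm(Blow up)}, {\rm(Soliton)} or {\rm(Exit)} according as $a-A(\ga)$ is positive, zero or negative.
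\end{theorem}

To our knowledge this has remained the best result; see the accounts in \cite{Ma,MP2}. Some decay is needed, because other blow up rates occur for specially prepared data which are close to $Q$ in $H^1$ \cite{MMR3,Ma}. Further rates are constructed in \cite{MP1,MP2}.

\subsection{Main results}

\begin{theorem}[Threshold manifold in $X_2$]\label{th:1}
Let $0<\al\ll\al^*\ll1$ and
\[
\cB=\Big\{\ga\in X_2:\ \int\ga Q=0,\ \|\ga\|_{X_2}<\al\Big\}.
\]
There is a function $A:\cB\to\R$, with $|A(\ga)|\les\|\ga\|_{L^2}^2$, such that the following holds.
\begin{itemize}
\item[(i)] For $\ga\in\cB$ and $|a|<\al$, the data $(1+a)Q+\ga$ lead to {\rm(Blow up)} if $a>A(\ga)$, to {\rm(Soliton)} if $a=A(\ga)$, and to {\rm(Exit)} if $a<A(\ga)$.
\item[(ii)] For every integer $m\ge2$, $A$ is of class $C^{m-1}$ on $\cB\cap X_m$ for the norm of $X_m$, and its derivative of order $m-1$ is Lipschitz on bounded sets.
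\item[(iii)] If $a=A(\ga)$ and $\ga\in X_m$ for some $m>3$, then $\si(t)-t/\la_\infty^2$ converges.
\end{itemize}
\end{theorem}

\begin{theorem}[Optimality of the weight]\label{th:2}
Consider data with $\|u_0-Q\|_{H^1}\les\al$.
\begin{itemize}
\item[(i)] Let $W\ge0$ be locally bounded on $[0,\infty)$, with $W(x)=o(x^2)$ at infinity. Then the data leading to {\rm(Blow up)} form a meagre subset of $H^1\cap L^2(\mathbf 1_{x>0}Wdx)$.
\item[(ii)] If $E(u_0)<0$, then neither {\rm(Exit)} nor {\rm(Soliton)} holds. If moreover $u_0\in X_m$ for some $m>1$, then $T_+<\infty$.
\item[(iii)] If $m>1$ and $\ga\perp Q$ is small enough in $X_m$, then $(1+a)Q+\ga$ leads to {\rm(Soliton)} for some $|a|<\al$. In $X_1$, the data leading to {\rm(Soliton)} form a meagre set.
\end{itemize}
\end{theorem}

Write $\check f(x)=f(-x)$. Since $u(-t,-x)$ is also a solution, we define the past regime of $u_0$ to be the regime of $\check u_0$.

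\begin{theorem}[Nine sets]\label{th:3}
Every neighborhood of $Q$ in the Schwartz space $\cS$ contains data realizing each of the nine pairs of past and future regimes.
\end{theorem}

\noindent{\bf Comments on the results}

\smallskip\noindent\emph{1. Comparison with Theorem \ref{th:old}.} By H\"older's inequality, the functions $\ga$ of Theorem \ref{th:old} satisfy $\|\ga\|_{X_2}\les\al_0^{4/5}$. Theorem \ref{th:1} thus contains that result, and shows that its manifold is $C^{9,1}$.

\smallskip\noindent\emph{2. Sharpness.} Negative energy data form a nonempty open subset of any neighborhood of $Q$. By Theorem \ref{th:2}, for any weight $o(x^2)$, generic such data belong to none of the three regimes. In $X_m$ with $1<m<2$, they blow up in finite time, but not at the universal rate. Finite time blow up at negative energy was first proved in \cite{MM2}, assuming $\int_x^\infty u_0^2\les x^{-6}$.

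\smallskip\noindent\emph{3. Regularity.} Higher regularity in stronger topologies was conjectured in \cite[Comment 3]{MMNR}, and it is remarked there that the method would need a smaller ball at each order. Here $\al$ is independent of $m$, so $A$ is $C^\infty$ on $\cB\cap\bigcap_mX_m$.

\smallskip\noindent\emph{4. Two-sided dynamics.} Theorem \ref{th:3} answers the question raised in \cite[Comment 5]{MMNR}. For exponentially unstable solitons, results of this kind go back to Nakanishi and Schlag \cite{NS}.

\smallskip\noindent\emph{5. What is not proved.} We do not claim that the number of derivatives in Theorem \ref{th:1}(ii) is optimal. For $1<m<2$, where the trichotomy fails, we do not know whether the value of $a$ in Theorem \ref{th:2}(iii) is unique.

\subsection{Notation and quoted results}
We write $(f,g)=\int fg$, $\|f\|=\|f\|_{L^2}$, $\|f\|_\loc^2=\int f^2e^{-|y|}$ and $\jt=1+t$. The symbol $\approx$ denotes a two-sided bound. For a bilinear form $\cN$ we put $\cN(f)=\cN(f,f)$. Let
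\[
\La f=\tfrac12f+yf',\quad V=5Q^4,\quad L=-\p_y^2+1-V,\quad
\pi(f)^2=(f,Q)^2+(f,\La Q)^2+(f,y\La Q)^2 .
\]
Then $LQ'=0$ and $L\La Q=-2Q$. Let $\cY$ be the space of smooth functions each of whose derivatives is $O((1+|y|)^ne^{-|y|})$ for some $n$. We use the following known facts.

\smallskip\noindent(F1) (\cite[Proposition 4]{MM1}, \cite[Lemmas 2.1 and 3.4]{MMR1}.) For some $c>0$ and all $g\in H^1$, both $(Lg,g)$ and $\int(3g_y^2+g^2-Vg^2+yV'g^2)$ are at least $c\|g\|_{H^1}^2-c^{-1}\pi(g)^2$.

\smallskip\noindent(F2) (\cite[Proposition 2.2]{MMR1}.) There is $P_0$ with $P_0'\in\cY$, $P_0(+\infty)=0$, $(LP_0)'=\La Q$ and $(P_0,Q)=\kappa:=\frac1{16}(\int Q)^2$.

\smallskip\noindent(F3) (\cite{Ka,KPV,KPV2}.) On compact subintervals of its lifespan, the solution depends smoothly on $u_0\in H^1$, and the flow preserves $\cS$. Let $\|v\|_{S(t)}=\|v\|_{L^\infty_tH^1_x}+\|v\|_{L^5_xL^{10}_t}+\|v_x\|_{L^5_xL^{10}_t}$, with norms taken on $[0,t]\times\R$. If $v_t+v_{xxx}=F_x+\tilde F$, then
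\[
\|v\|_{S(t)}\les\|v(0)\|_{H^1}+\|F\|_{L^1_xL^2_t}+\|F_x\|_{L^1_xL^2_t}+\|\tilde F\|_{L^1_tH^1_x}.
\]
By H\"older's inequality, $F=v_1\cdots v_5$ contributes at most $C\prod\|v_j\|_{S(t)}$.

\smallskip\noindent(F4) (\cite{W}.) If $\|u\|=\|Q\|$ and $E(u)=0$, then $\pm u\in\mathcal Q$.

\smallskip
We compute with Schwartz solutions. The integrated estimates extend to general data by (F3) and Fatou's lemma.

\subsection{Sketch of the proof}
Several tools come from \cite{MMR1}: the profile $P$ and its coefficient $b$, the energy--virial functional, the almost conservation of $b/\la^2$, and the use of a separation time. The $L^1$-type functional $J$ appears there and in \cite{MM2}. From \cite{MMNR} we take the relaxation of the orthogonality conditions, the shooting argument, the backward integration of $b$ and the scattering argument.

In Section \ref{s2} we compose the energy--virial functional with a resolvent, in the exponentially weighted spaces of Pego and Weinstein \cite{PW} (see \cite{MT} for their use in $L^2$). This gives a Lyapunov form at the $L^2$ level. We couple it to a weight $\om(\tau+\la y)$ with a free clock $\tau$; a related coupling with $(\la y)^k$ is used in \cite{Ma}. During blow up one can take $\tau\approx1/\la$, and then $\om=x^2$ is exactly what is needed to control $b/\la^2$ (Section \ref{s3}).

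In Section \ref{s4} we approximate the manifold by the smooth hypersurfaces $\{b(T)=0\}$. We differentiate with respect to the data at fixed $(t,x)$, so that no space derivative is lost. Each differentiation costs one power of $t$, which is paid for by one power of the weight.

Section \ref{s5} localizes $J$ to obtain necessary conditions on the tail of $u_0$. In Section \ref{s6} we send a fast wave packet across the soliton. If the past and future manifolds coincided, they would have to be tangent to the vector field $(u^3)_x$, and (F4) rules this out.

\section{Decomposition and estimates near the soliton}\label{s2}

\subsection{A Lyapunov form for the linearized flow}
Let $h_1=\|\La Q\|^{-2}(L\p_y-1)\La Q$ and $h_2=\|\La Q\|^{-2}(L\p_y-1)(y\La Q)$, and set
\[
\cL f=\p_yLf+(f,h_1)\La Q+(f,h_2)Q',\qquad\cL_0=-\p_y^3+\p_y .
\]
By parity and $(Q',y\La Q)=\|\La Q\|^2$,
\begin{equation}\label{orth}
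(\cL f,Q)=0,\qquad(\cL f,\La Q)=-(f,\La Q),\qquad(\cL f,y\La Q)=-(f,y\La Q).
\end{equation}
We shall often use Kato's identity
\begin{equation}\label{kato}
2(\phi f,\cL_0f)=-\int\big(3\phi'f_y^2+(\phi'-\phi''')f^2\big).
\end{equation}
For a small $\beta>0$, fixed by the next lemma, put
\[
\theta(y)=(e^{-\beta y}+e^{y/8})^{-1},\qquad D(f)=\int\theta^2(f_y^2+f^2).
\]

\begin{lemma}\label{lyap}
If $\beta$ is small enough, there are a smooth function $\varphi\approx\min(1,e^{2\beta y})$ with $|\varphi-\mathbf 1_{y>0}|+|\varphi'|\les\theta^2$, and a nonnegative symmetric bilinear form $\cG$ with
\begin{equation}\label{G}
|\cG(f,g)|\les\min\big(\|\theta f\|\,\|\theta g\|_{H^{-2}},\ \|f\|\,\|\theta^2g\|_{H^{-2}}\big),
\end{equation}
such that $\cN(f,g)=(\varphi f,g)+\cG(f,g)$ satisfies $2\cN(f,\cL f)\le-cD(f)+C(f,Q)^2$.
\end{lemma}

\begin{proof}
Write $\|f\|_{H^k_\beta}=\|e^{\beta y}f\|_{H^k}$.

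{\bf Step 1.} The energy--virial form. Let $\Psi$ be smooth and nondecreasing, equal to $1$ near $0$ and to $e^z$ for $|z|\ge1$, with $|e^{-z}\Psi(z)-1|\le c_1$. Put $\psi(y)=\Psi(2\beta y)$, $\phi(y)=e^{2\beta y}$ and
\[
\cF(f)=\int\big(\psi(f_y^2-Vf^2)+\phi f^2\big).
\]
Assume $\pi(f)=0$ and let $g=e^{\beta y}f$, so that $\pi(g)\les\beta\|g\|$. Then $\cF(f)=(Lg,g)+O(c_1+\beta)\|g\|_{H^1}^2$. Fixing $c_1$ small, we get $\cF(f)\approx\|f\|_{H^1_\beta}^2$ from (F1). Integration by parts gives
\begin{align*}
2\cF(f,\p_yLf)={}&-\int\big(3\psi'f_{yy}^2+(\psi'-\psi'''+3\phi')f_y^2+(\phi'-\phi''')f^2\big)+\int\big(\phi'V-(\phi-\psi)V'\big)f^2\\
&+4\int\psi'Vf_y^2+\int\big((\psi V'')'-(\psi V)'''+\psi'(V-V^2)\big)f^2 .
\end{align*}
The coefficients on the second line vanish for $|y|\le c/\beta$ and decay like $V$. Hence
\[
2\cF(f,\p_yLf)\le-2\beta\int(3g_y^2+g^2-Vg^2+yV'g^2)+C\beta^2\|g\|_{H^1}^2 .
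\]
For $h=\La Q$ or $h=Q'$, we have $\cF(f,h)=(f,Lh+2\beta yh)+O(\beta^2\|g\|)$. The first term is zero, because $Lh$ and $yh$ are combinations of $Q,\La Q,y\La Q$. By (F1), we can fix $\beta<1/16$ so small that
\begin{equation}\label{step1}
\cF(f,\cL f)\le-c\|f\|_{H^1_\beta}^2\quad\text{whenever }\pi(f)=0 .
\end{equation}

{\bf Step 2.} Lowering the regularity. For $0\le\beta'\le2\beta$ and $M\ge1$, the symbol of $e^{\beta'y}(M-\cL_0)e^{-\beta'y}$ has modulus $\gtrsim M+|\xi|^3$. Also $\cL-\cL_0$ is bounded from $H^1_{\beta'}$ to $H^0_{\beta'}$. For $M$ large, a Neumann series therefore defines $\cK=(M-\cL)^{-1}$ as an isomorphism $H^{-2}_{\beta'}\to H^1_{\beta'}$, consistently in $\beta'$. By \eqref{orth}, $\cL$ and $\cK$ preserve the condition $\pi(f)=0$. Let $\Pi$ be the $L^2$-orthogonal projection on $\{\pi=0\}$ and
\[
\cN_1(f,g)=(e^{2\beta y}f,g)+C_1\cF(\cK\Pi f,\cK\Pi g).
\]
If $\pi(f)=0$, then \eqref{step1} applied to $\cK f$ gives $\cF(\cK f,\cK\cL f)\le-c\|f\|_{H^{-2}_\beta}^2$. By \eqref{kato}, $(e^{2\beta y}f,\cL f)\le-c\|f\|_{H^1_\beta}^2+C\|f\|_{H^0_\beta}^2$. Interpolating and taking $C_1$ large, we obtain
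\[
2\cN_1(f,\cL f)\le-c\|f\|_{H^1_\beta}^2+C\pi(f)^2 .
\]
This holds first when $\pi(f)=0$, and then in general, since the terms involving $f-\Pi f$ are $O(\pi(f)\|f\|_{H^0_\beta})$.

{\bf Step 3.} Cutting off on the right. Let $\chi_R$ be a translate of a fixed smooth function, equal to $1$ for $y\le R$ and to $0$ for $y\ge R+1$. We have $|\cN_1(f,g)|\les\|f\|_{H^1_\beta}\|g\|_{H^{-1}_\beta}$ and
\[
\|[\cL,\chi_R]f\|_{H^{-1}_\beta}+\pi((1-\chi_R)f)\les e^{\beta R}\|f\|_{H^1(R,R+1)}+e^{-R/4}\|f\|_\loc .
\]
So, with constants independent of $R$,
\[
2\cN_1(\chi_Rf,\chi_R\cL f)\le-c\|\chi_Rf\|_{H^1_\beta}^2+Ce^{2\beta R}\|f\|_{H^1(R,R+1)}^2+Ce^{-R/2}\|f\|_\loc^2+C\pi(f)^2 .
\]
The function $\Phi=(1+e^{-(y-R)/4})^{-1}$ satisfies $|\Phi'''|\le\Phi'/16$ and $0<\Phi'\le\Phi\le e^{(y-R)/4}$. By \eqref{kato},
\[
2(\Phi f,\cL f)\le-\tfrac12\int\Phi'(f_y^2+f^2)+Ce^{-R/4}\|f\|_\loc^2 .
\]
Add $C_2e^{2\beta R}$ times this inequality to the preceding one, with $C_2$ large. Uniformly in $R$, we have $\|f\|_\loc^2\les\|\chi_Rf\|_{H^0_\beta}^2+\int\Phi'f^2$. Since $2\beta<1/4$, we can fix $R$ so large that the sum is at most $-cD(f)+C\pi(f)^2$. Define $\cN$ by
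\[
C_2e^{2\beta R}\big(\cN(f)-(\Phi f,f)\big)=\cN_1(\chi_Rf)+C_3\big((f,\La Q)^2+(f,y\La Q)^2\big).
\]
For $C_3$ large, \eqref{orth} gives the required inequality. Here $\varphi=\Phi+C_2^{-1}e^{2\beta(y-R)}\chi_R^2$. Finally, \eqref{G} holds because $\cF$ is bounded on both $H^1_\beta\times H^1_\beta$ and $H^1\times H^1_{2\beta}$.
\end{proof}

\subsection{Weighted functionals}
A smooth function $\om>0$ on $(0,\infty)$ is a \emph{weight of order $p\ge1$} if
\[
0\le x\om'\le p\,\om,\qquad x|\om''|+x^2|\om'''|\le p\,\om' .
\]
Examples are $x^m$ for $m\ge0$, and $x^3/(x+R)$, whose order is independent of $R>0$. Let $K=C_0p$, where $C_0$ is a large absolute constant. Given a function $\la(s)>0$, a \emph{clock} is a function $\tau(s)$ with
\[
\tau\ge K\la,\qquad0\le\tau_s\le\la/2 .
\]
Fix a smooth nondecreasing $r$ with $r=0$ for $y\le0$ and $r=y$ for $y\ge1$. Set $\phi=\om(\tau+\la r(y))-\om(\tau)$ and
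\[
\cH(f,g)=\om(\tau)\cN(f,g)+(\phi f,g),\qquad\cD(f)=\om(\tau)D(f)+\int_1^\infty\phi_y(f_y^2+f^2).
\]
Then $\cH(f)\approx\om(\tau)\|\theta f\|^2+\int_0^\infty\om(\tau+\la y)f^2$. For $\om=1$ we have $\cH=\cN$, and no clock is needed.

\begin{lemma}\label{weight}
The following estimates hold with constants independent of $p$. First,
\begin{align}
|\cH(f,F)|&\les\om(\tau)\|\theta f\|\,\|(\theta+e^{y/4})F\|,\label{H1}\\
|\cH(f,F_y)|&\les\om(\tau)D(f)^{\frac12}\|\theta F\|+\int_0^\infty\om(\tau+\la y)(|f|+|f_y|)|F|\label{H2}\\
&\les\om(\tau)D(f)^{\frac12}\|(\theta+e^{y/4})F\|,\notag\\
|\cH(f,(qf^j)_y)|&\les\big\||q|+e^{y_+/2}|q'|\big\|_{L^\infty}\|f\|^{j-1}\cD(f)\qquad(1\le j\le5).\label{H3}
\end{align}
Second, if $f_s=\cL f+\Om\La f+Zf_y+g$, where $\Om=\la_s/\la$ and $|\Om|+|Z|\ll1$, then
\begin{equation}\label{dH}
\frac d{ds}\cH(f)+c\cD(f)\le C\om(\tau)\Big((f,Q)^2+|\Om|\,\|f\|^{\frac14}D(f)^{\frac78}\Big)+2\cH(f,g).
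\end{equation}
\end{lemma}

\begin{proof}
For $y\ge0$ we have $\om(\tau+\la y)\le\om(\tau)e^{y/C_0}$ and $\phi+\phi_y\les C_0^{-1}\om(\tau)e^{y/8}$. On $[0,1]$, the functions $\phi_s$ and $\phi_{yyy}$ are $O(C_0^{-1}\om(\tau))$. On $[1,\infty)$, $|\phi_{yy}|+|\phi_{yyy}|\les C_0^{-1}\phi_y$. With \eqref{G}, this gives \eqref{H1} and \eqref{H2}.

For \eqref{H3}, put $h=\om(\tau)\varphi+\phi$ and use
\[
\int hf(qf^j)_y=\frac1{j+1}\int(hq'-jh'q)f^{j+1}.
\]
Then sum over unit intervals $I$ the Gagliardo--Nirenberg inequality
\begin{equation}\label{GN}
\int_I|f|^n\les\|f\|^{n-2}\|f\|_{H^1(I)}^2\qquad(2\le n\le6).
\end{equation}
For the part coming from $\cG$, use the first bound in \eqref{G} if $j=1$. If $j\ge2$, use the second one, together with $\|\theta^2F_y\|_{H^{-2}}\les\|\theta^2F\|_{L^1}$ and \eqref{GN}.

We turn to \eqref{dH}. The contribution of $\om(\tau)\frac d{ds}\cN(f)$ is controlled by Lemma \ref{lyap}, by $|\cN(f,f_y)|\les D(f)$, and by
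\[
|\cN(f,\La f)|\les\|\theta f\|\,\|(1+|y|)\theta f\|\les\|\theta f\|^{\frac74}\|f\|^{\frac14}.
\]
Apart from $2(\phi f,g)$, the remaining terms are
\[
\tau_s\om'(\tau)\cN(f)-3\int\phi_yf_y^2+\int\big(\phi_s-(1+Z+\Om y)\phi_y+\phi_{yyy}\big)f^2+2(\phi f,(\cL-\cL_0)f).
\]
Up to errors $O(C_0^{-1}\om(\tau)D(f))$, which are absorbed, we may drop the last term, restrict the integrals to $y>1$, and replace $\cN(f)$ by $\int_1^\infty f^2$. For $y>1$,
\[
\tau_s\om'(\tau)+\phi_s-\Om y\phi_y=\tau_s\om'(\tau+\la y)\le\tfrac12\phi_y .
\]
So the total coefficient of $f^2$ there is at most $-\frac14\phi_y$.
\end{proof}

\subsection{Decomposition of the flow}
Let $\delta=2\al^*$ and $\|u_0-Q\|_{H^1}\les\al\ll\delta^2$. We write $u=(Q+\eta)_{\la,\si}$ and $s=\int_0^t\la^{-3}$. The parameters are defined by $\la(0)=1$, $\si(0)=0$ and the ordinary differential equations
\[
\Om:=\frac{\la_s}\la=(\eta,h_1),\qquad Z:=\frac{\si_s}\la-1=(\eta,h_2).
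\]
We view all quantities as functions of $s$ or of $t$. With $\cR(\eta)=(Q+\eta)^5-Q^5-V\eta$,
\begin{equation}\label{eta}
\eta_s=\cL\eta+\Om\La\eta+Z\eta_y-\p_y\cR(\eta).
\end{equation}
Let $[0,s^*)$ be the maximal interval on which this decomposition exists with $\|\eta\|<\delta$. Put $b=\kappa^{-1}(\eta,Q)$. The conservation laws and $\int\eta^6\les\delta^4\|\eta_y\|^2$ give
\begin{equation}\label{cons}
\|\eta\|^2+2\kappa b=\|\eta(0)\|^2+2\kappa b(0),\qquad
\tfrac14\|\eta_y\|^2\le\la^2E(u_0)+\kappa b+C\|\eta\|_\loc^2 .
\end{equation}

Let $P\in P_0+\operatorname{span}(\La Q,Q')$ be orthogonal to $\La Q$ and $y\La Q$. Then $\cL P$ lies in $\operatorname{span}(\La Q,Q')$, so it vanishes by \eqref{orth}. Thus
\[
\cL P=0,\qquad(P,h_1)=-1,\qquad(P,Q)=\kappa .
\]
Fix $\chi\in C_c^\infty$ equal to $1$ on $[-1,1]$, and set $P_b(y)=b\chi(by)P(y)$ and $\e=\eta-P_b$. Then $\|\e\|\les\delta^{1/2}$ and $|(\e,Q)|\les b^2$. When $D,\cN,\cH,\cD$ appear without an argument, they are evaluated at $\e$. For $h\in\cY$ and $2\le j\le5$, the definitions and \eqref{GN} give
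\begin{equation}\label{basic}
|\Om+b|\les\|\e\|_\loc+b^2,\qquad|(\eta,h)|\les\|\e\|_\loc+|b|,\qquad\int|h\eta^j|\les D+|b|^j .
\end{equation}
Finally, let $\rho=(L-1)P\in\cY$ and $\varrho(y)=-\frac1{4\kappa}\int_{-\infty}^y\La Q$. Since $\int\La Q=-\frac12\int Q$, we have $\varrho(+\infty)>0$. Define
\[
\ell=\frac b{\la^2}\Big(1-\frac{(\eta,\rho)}\kappa\Big),\qquad J=(\eta,\varrho),\qquad\mu=\la^{\frac12}(1+J).
\]
We use $J$ and $\mu$ only when $u_0\in X_m$ with $m>1$. For $\om=x^m$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{J}
|J|\les_m|b|+(\la\tau^{m-1})^{-\frac12}\cH^{\frac12}.
\end{equation}

\begin{proposition}\label{laws}
On $[0,s^*)$,
\begin{equation}\label{law}
b_s\le-b^2+CD,\qquad|\ell_s|\les\la^{-2}(D+|b|^3),\qquad\mu_s=\la^{\frac12}\Big(-\frac b2+O(D+b^2)\Big).
\end{equation}
For any weight and any clock, with constants independent of both,
\begin{equation}\label{mono}
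\frac{d\cH}{ds}+c\cD\le C\om(\tau)b^4 .
\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1.} The laws of $b$ and $\ell$. By \eqref{eta},
\begin{equation}\label{bs}
\kappa b_s=(\cR(\eta),Q')-\Om(\eta,\La Q)-Z(\eta,Q')=O(D+b^2).
\end{equation}
Hence $\kappa(b_s-2\Om b)=q(\eta)+O(D+|b|^3)$, where
\[
q(f)=10(Q^3Q',f^2)-(f,h_1)(f,\La Q+2Q)-(f,h_2)(f,Q').
\]
For $f\in\cS$, integration by parts gives $q(f)=((L-1)f,\cL f)$. Apply this to $bP\chi(\cdot/n)+f$ and let $n\to\infty$. Since $\cL P=0$, we get
\[
q(bP+f)=b(f,\cL^*\rho)+q(f).
\]
By continuity this holds whenever $\|f\|_\loc<\infty$. We take $f=\eta-bP$. As $(P,\cL^*\rho)=0$,
\[
\kappa(b_s-2\Om b)=b(\eta,\cL^*\rho)+O(D+|b|^3),\qquad|(\eta,\cL^*\rho)|\les D^{\frac12}+b^2 .
\]
With \eqref{basic}, this gives the first estimate in \eqref{law}. The second follows because $\frac d{ds}(\eta,\rho)=(\eta,\cL^*\rho)+O(D+b^2)$.

{\bf Step 2.} The law of $\mu$. We have $(\La Q,\varrho)=-\frac12$, $(Q',\varrho)=0$ and $L\varrho'=Q/(2\kappa)$. Hence $(\cL\eta,\varrho)=-\frac12(b+\Om)$. Also $(\La\eta,\varrho)=-\frac12J-(\eta,y\varrho')$. Therefore
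\begin{equation}\label{mus}
\mu_s=\la^{\frac12}\Big(-\frac b2-\Om(\eta,y\varrho')-Z(\eta,\varrho')+(\cR(\eta),\varrho')\Big).
\end{equation}

{\bf Step 3.} Monotonicity. The function $\e$ solves the equation of Lemma \ref{weight} with $g=g_0-\sum_{j=1}^5(q_j\e^j)_y$. Here $q_1=5(Q+P_b)^4-V$, $q_j=\binom5j(Q+P_b)^{5-j}$ for $j\ge2$, and
\[
g_0=\cL P_b+\Om\La P_b+Z\p_yP_b-\p_y\cR(P_b)-b_s\p_bP_b .
\]
By $\cL P=0$, \eqref{basic} and \eqref{bs}, we have $|g_0|\les(D+b^2)e^{-y_+/2}$. So \eqref{H1} and \eqref{H3} give
\[
|\cH(\e,g)|\les\delta^{\frac12}\cD+\om(\tau)b^2D^{\frac12}.
\]
Moreover $|\Om|D^{7/8}\les D+b^8$, since $\|\e\|_\loc\les\min(1,D^{1/2})$. Now \eqref{dH} gives \eqref{mono}.
\end{proof}

\begin{lemma}\label{exit}
On $[0,s^*)$,
\begin{equation}\label{global}
|b|+\|\eta\|_\loc+\int_0^{s^*}(D+b^2)\,ds\les\delta^2 .
\end{equation}
If $s^*<\infty$, then {\rm(Exit)} holds. If $s^*=\infty$, then the decomposition covers $[0,T_+)$.
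\end{lemma}

\begin{proof}
By \eqref{cons}, $|b|\les\delta^2$. By \eqref{law}, $\int b^2\les\delta^2+\int D$. By \eqref{mono} with $\om=1$, $\cN+\int D\les\al^2+\delta^4\int b^2$. Together these give \eqref{global}.

If $s^*<\infty$, then $\log\la$ and $\|u\|_{H^1}$ stay bounded, by \eqref{cons}. So the decomposition extends to $s^*$, and $\|\eta(s^*)\|=\delta$. Suppose that $\|Q+\eta(s^*)-\tilde Q\|<\delta/2$ for some $\tilde Q\in\mathcal Q$. Then the parameters of $\tilde Q$ are $(1,0)+O(\delta)$, so $|(\eta,Q-\tilde Q)|\les\delta^3$ by \eqref{global}. This gives $\|Q+\eta-\tilde Q\|^2\ge\delta^2-C\delta^3$, a contradiction.

Finally, on a compact subinterval of $[0,T_+)$, $u(t)$ ranges in a compact subset of $L^2$. Then $\|\eta\|<\delta$ keeps $\log\la$, and hence $s$, bounded.
\end{proof}

\section{Classification of the dynamics in $X_2$}\label{s3}

Let $\cO=\{(1+a)Q+\ga:|a|<\al,\ \ga\in\cB\}$. For such data, $b(0)=a\|Q\|^2/\kappa$. Put $b_*=\al\|Q\|^2/(2\kappa)$. The \emph{separation time} $t_1\in[0,\infty]$ is the supremum of the times up to which $s<s^*$ and
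\[
|b(t)|<b_*\jt^{-\frac32}.
\]
We set $t_1=0$ if $|a|\ge\al/2$. The function $w=u-Q_{\la,\si}=\eta_{\la,\si}$ satisfies
\begin{equation}\label{w}
w_t+\big(w_{xx}+(Q_{\la,\si}+w)^5-Q_{\la,\si}^5\big)_x=\la^{-3}(\Om\La Q+ZQ')_{\la,\si}.
\end{equation}

\subsection{Before the separation time}

\begin{lemma}\label{plateau}
Take $\om=x^2$ and $\tau=2K+s/4$. For finite $0\le t\le t'\le t_1$,
\begin{gather}
|\la-1|+|J|+\|w\|_{S(t)}\les\al,\qquad\cH+\int_0^{t_1}\jt^2(D+b^2)\,dt\les\al^2,\label{P1}\\
|b(t')-b(t)|\les\al^2\jt^{-2}.\label{P2}
\end{gather}
If $t_1=\infty$, then {\rm(Soliton)} holds. The sets $\cO_\pm=\{t_1<\infty,\ \pm b(t_1)>0\}$ are open, and their union is $\{t_1<\infty\}$.
\end{lemma}

\begin{proof}
As long as $\frac12\le\la\le2$, $\tau$ is a clock and $s\approx t$. Then \eqref{mono} gives $\cH+\int\jt^2D\les\al^2$. By \eqref{J} and \eqref{law}, $|J|\les\al\jt^{-1/2}$ and $\int|\mu_s|\les\al$, so $|\la-1|\les\al$. Estimate \eqref{P2} follows from \eqref{bs}. Since $E(u_0)=-\kappa b(0)+O(\al^2)$, \eqref{cons} then gives $\|\eta\|_{H^1}\les\al$.

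By continuity, these bounds hold up to $t_1$. If $t_1<\infty$, the decomposition therefore extends beyond $t_1$, and $|b(t_1)|\ge b_*\jb{t_1}^{-3/2}$. For $t\le t'$, \eqref{P2} gives $|b(t)|\les\al\jb{t'}^{-3/2}+\al^2\jt^{-2}$. Hence $\int_0^{t'}\jt^2b^2\les\al^2$.

Let $\|F\|_*^2=\int e^{|x-\si(t)|/2}(F^2+F_x^2)\,dx$. Since $\si_t=O(1)$, summation over unit time intervals and the Cauchy--Schwarz inequality give
\begin{equation}\label{local}
\|F\|_{L^1_xL^2_t}+\|F_x\|_{L^1_xL^2_t}+\|F\|_{L^1_tH^1_x}\les\Big(\int\jt^2\|F\|_*^2\,dt\Big)^{\frac12}.
\end{equation}
Apart from $w_t+w_{xxx}+(w^5)_x$, each term of \eqref{w} has the form $F$ or $F_x$ with $\|F\|_*^2\les D+b^2$. By (F3), $\|w\|_{S(t)}\les\al+\|w\|_{S(t)}^5$, and \eqref{P1} follows. If $t_1=\infty$, the same estimates on $[t,t']$ show that $e^{t\p_x^3}w(t)$ is Cauchy in $H^1$. Moreover $\mu$ converges and $J,Z\to0$. This is (Soliton).

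Let $u_0\in\cO_+$ have separation time $t_1$. Nearby data satisfy $b>-b_*\jt^{-3/2}$ on $[0,t_1]$ and $b(t_1)>\frac12b_*\jb{t_1}^{-3/2}$. If they separate by the time $t_1$, they belong to $\cO_+$. Otherwise, \eqref{P2} gives $b\ge\frac14b_*\jb{t_1}^{-3/2}$ from $t_1$ until they separate, and again they belong to $\cO_+$. The case of $\cO_-$ is the same.
\end{proof}

\subsection{After the separation time}

\begin{proposition}\label{after}
Data in $\cO_-$ lead to {\rm(Exit)}, and data in $\cO_+$ lead to {\rm(Blow up)}.
\end{proposition}

\begin{proof}
Let $s_1=s(t_1)$ and $\ell_1=\ell(s_1)$. By Lemma \ref{plateau}, $|\ell_1|\approx\al\jb{t_1}^{-3/2}$ and $\cN(s_1)\les\al|\ell_1|$. We work on the maximal subinterval of $[s_1,s^*)$ starting at $s_1$ on which
\begin{equation}\label{boot}
|\ell-\ell_1|\le\tfrac12|\ell_1|,\qquad|J|\le\tfrac12 .
\end{equation}
All integrals below start at $s_1$. Define $\bar\la$ by $\bar\la(s_1)=1$ and $(\log\bar\la)_s=-b/(1+J)$. By \eqref{law} and \eqref{global}, $\log(\mu^2/\bar\la)$ has total variation $O(\delta^2)$. Hence
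\begin{equation}\label{bar}
\bar\la\approx\la,\qquad b/\ell_1\approx\la^2,\qquad(\bar\la^{-2})_s/\ell_1\approx1 .
\end{equation}
We use $\om=x^2$ and a new clock with $\tau(s_1)=C_1K$, where $C_1$ is a large absolute constant. Then $\cH(s_1)\les\al^2$.

{\bf Step 1.} The case $\ell_1<0$. Here $\bar\la$ increases, and $\tau=C_1K\bar\la$ is a clock because $|b|\les\delta^2$. Since $\tau^2b^4\les\delta^6(\bar\la^2)_s$, \eqref{mono} gives $\cH\les\al^2+\delta^6\la^2$. So $|J|\les\delta^2$ by \eqref{J}. Next, multiply \eqref{mono} for $\om=1$ by the decreasing function $\bar\la^{-2}$ and integrate. With \eqref{law}, this gives
\[
|\ell-\ell_1|\les\cN(s_1)+\int\la^{-2}|b|^3\les\al|\ell_1|+|\ell_1|\int b^2\les\delta^2|\ell_1|.
\]
So \eqref{boot} persists up to $s^*$. Since $\bar\la^{-2}>0$, \eqref{bar} forces $s^*<\infty$, and Lemma \ref{exit} applies.

{\bf Step 2.} The case $\ell_1>0$. Now $\la^{-2}\approx1+\ell_1(s-s_1)$. Take $\tau=C_1K+\frac12\int_{s_1}^s\la$. Direct integration gives
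\[
\la^{-1}\approx1+\ell_1\tau,\qquad\la\tau\gtrsim1,\qquad\int b^2+\int\tau^2b^4\les\ell_1,\qquad\int b^4\les\ell_1^3 .
\]
By \eqref{mono}, $\cH+\int\tau^2D\les\al$ and $\int D\les\al\ell_1$. Consequently $|J|\les\al^{1/2}$ and
\[
\int|\ell_s|\les\int(1+\ell_1^2\tau^2)D+\ell_1\int b^2\les\al\ell_1 .
\]
Also $\|\eta\|^2\les\al$ by \eqref{cons}. Thus \eqref{boot} persists, $s^*=\infty$, the solution stays in $\mathcal T_{\al^*}$, and $T_+=t_1+\int\la^3ds<\infty$. Since $\|\eta\|_\loc\to0$, we get $b/\la^2\to\ell_0:=\lim\ell>0$.

It remains to show that $J\to0$. Let $\cH^R$ be the functional built on the weight $x^3/(x+R)$, which is at least $x^2/2$ for $x\ge R$. Since $\tau\to\infty$, \eqref{mono} gives
\[
\limsup_{s\to\infty}\cH(s)\les\cH^R(s_1)+\int_{s_1}^\infty\frac{\tau^3}{\tau+R}\,b^4 .
\]
The right side tends to $0$ as $R\to\infty$, by dominated convergence. So $J\to0$ by \eqref{J}.

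It follows that $\la/\bar\la$ has a limit $c>0$, and $\bar\la_t=-\bar\la b\la^{-3}(1+J)^{-1}\to-\ell_0/c$. Hence $\la\sim\ell_0(T_+-t)$. Finally, $\|\eta_y\|\to0$ by \eqref{cons}, so $\la\|u_x\|\to\|Q'\|$.
\end{proof}

\section{Construction and regularity of the manifold}\label{s4}

\subsection{Derivatives with respect to the data}
Consider a curve of data $(1+a(\xi))Q+\ga+\xi g$, where $\ga,g\in\cS$ are orthogonal to $Q$. Assume that at $\xi=0$ the data lie in $\cO$ and $t_1>T$. We work on $[0,T]$, and no constant depends on $T$.

Let $w_k,\la_k,\si_k,b_k,\mu_k$ be the $k$-th derivatives in $\xi$ at $\xi=0$, \emph{taken at fixed $(t,x)$}. We then regard $w_k$ as a function of $y=x-\si(t)$, and put
\[
d_k^2=\int e^{-|y|/2}\big(w_k^2+(\p_yw_k)^2\big),\qquad p_k=|\la_k|+|\si_k| .
\]
By Lemma \ref{plateau},
\begin{equation}\label{d0}
d_0^2\les D+b^2,\qquad\int_0^T\jt^2d_0^2+\jt^2\|w_0\|_\loc^2+\int_0^\infty(\jt+y)^2w_0^2\,dy\les\al^2 .
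\end{equation}
We use two instances of Lemma \ref{weight}, both with scale $1$ and time $t$. The functional $\cH_m$ has $\om=x^m$ and $\tau=K+t/2$. The functional $\cH_*$ has $\om=x^2$ and $\tau=K$. For $k,n\ge1$ and $m\ge2$, set
\begin{align*}
N_k^{m,n}(t')^2&=\sup_{t\le t'}\jt^{-2n}\big(\cH_m(w_k)+\jt^2\cH_*(w_k)\big)+\int_0^{t'}\jt^{m-2n}D(w_k)\,dt,\\
\Sigma_k^n(t')&=\sup_{t\le t'}\jt^{-n}\big(|\si_k|+\jt|\la_k|\big).
\end{align*}
For a given $m$, we denote by $(\mathrm H_0)$ the bound $\int_0^T\jt^md_0^2\les1$. For $i\ge1$, we denote by $(\mathrm H_i)$ the bound
\[
N_i^{m,i}(T)+\Sigma_i^i(T)+\sup_{t\le T}\big(|b_i|+\jt^{-i}\|w_i\|_{S(t)}\big)\les1,
\]
where the norm $S(t)$ refers to the variables $(t,x)$. These bounds imply the same bounds for smaller $m$.

\begin{lemma}\label{lin}
Let $m\ge\max(k,2)$. Assume either that $k=1$ and $n\in\{1,2\}$, and put $\iota=0$; or that $k=n\ge2$ and $(\mathrm H_0),\dots,(\mathrm H_{k-1})$ hold, and put $\iota=1$. Then $N=N_k^{m,n}$ and $\Sigma=\Sigma_k^n$ satisfy
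\begin{align}
|\p_tb_k|&\les d_0d_k+p_kd_0^2+\mathcal E,\qquad\text{where }\int_0^T\jt^{m-k}\mathcal E\les\iota,\label{L1}\\
N(t')^2&\les N(0)^2+\int_0^{t'}\jt^{m-2n}(b_k^2+p_k^2d_0^2)\,dt+\iota,\label{L2}\\
\Sigma(t')&\les N(t')+\sup_{t\le t'}\jt^{1-n}\int_0^t(|b_k|+d_0d_k+p_kd_0^2)+\iota,\label{L3}\\
\jt^{-n}\|w_k\|_{S(t)}&\les\|w_k(0)\|_{H^1}+N(t)+\Sigma(t)+\iota.\label{L4}
\end{align}
The constants depend on $m$ and on those in $(\mathrm H_i)$, but the required smallness of $\al$ does not.
\end{lemma}

\begin{proof}
Terms containing a derivative of order $k$ have the same form as for $k=1$. For this reason, every factor $\al$ below comes with an absolute constant. For $0\le i<k$ we have
\begin{equation}\label{low}
\|w_i\|_{H^1}\les\jt^i,\qquad\|w_i\|_\loc\les\jt^{i-1},\qquad|w_i(y)|\les\jt^i(\jt+y)^{-\frac12}\quad(y>0).
\end{equation}
The last bound follows from $w_i(y)^2\le2\|w_i\|_{L^2(y,\infty)}\|\p_yw_i\|$. Put $e=\iota\sum_{i<k}\jt^{k-i}d_i$, so that $\int\jt^{m-2k}e^2\les\iota$.

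{\bf Step 1.} The parameters. By \eqref{bs} and \eqref{mus}, $b_t$ and $\mu_t+\frac12\la^{-5/2}b$ are finite sums of products of a power of $\la$ and of integrals $\int w^jh(\frac{x-\si}\la)dx$ with $h\in\cY$. Each product has degree at least two in $w$. Differentiate $k$ times. Bound two factors $w_i$ by $d_i$, and the other factors by \eqref{low} and $p_i\les\jt^i$. This gives \eqref{L1} with $\mathcal E=\jt^{-k}e^2$, and
\[
|\p_t\mu_k|\les|b_k|+|b\la_k|+d_0d_k+p_kd_0^2+\mathcal E+\iota\big(\jt^{k-1}|b|+\jt^{k-2}\big).
\]
Next differentiate $\mu=\la^{1/2}+\int w\varrho(\frac{x-\si}\la)dx$ and $\si_t=\la^{-2}(1+Z)$. Since $\varrho'\in\cY$, \eqref{d0} and \eqref{low} give
\[
|\la_k|+|\p_t\si_k|\les|\mu_k|+\cH_*(w_k)^{\frac12}+\al\jt^{-1}p_k+\iota\jt^{k-1}.
\]
We have $\si_k(0)=0$, $|\mu_k(0)|\les N(0)$ and $\int|b|\les\al$. Integrating, and absorbing a term $O(\al\Sigma)$, we obtain \eqref{L3}.

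{\bf Step 2.} The remainder. Differentiating \eqref{w} gives, in the variables $(t,y)$,
\[
\p_tw_k=\cL w_k+(\si_t-1)\p_yw_k-\p_y\big(\p_\xi^k(w^5)\big)+F_y+\tilde F,
\]
where $|\si_t-1|\les\al$ and $\|F\|_*+\|\tilde F\|_*\les\al d_k+p_kd_0+e$. Differentiating $\kappa b=(w,Q_{\la,\si})$ gives $|(w_k,Q)|\les|b_k|+\al d_k+p_kd_0+e$.

Let $\cH$ be $\cH_m$ or $\cH_*$. The function $\p_\xi^k(w^5)$ is a sum of products $\Gamma w_i$, where $i\ge1$ is the largest index and $\Gamma$ is the product of the four other factors. By \eqref{low}, $\|\Gamma\|_{L^\infty}\les\jt^{k-i}$, and $|\Gamma|\les\jt^{k-i}(\jt+y)^{-2}$ for $y>0$. If $i=k$, then $\|\Gamma\|_{L^\infty}\les\al^4$. Since $\om'(x)\ge\om(x)/x$, the first bound in \eqref{H2} gives
\[
|\cH(w_k,(\Gamma w_i)_y)|\le C\cD(w_k)^{\frac12}\Big(\|\Gamma\|_{L^\infty}^2\om(\tau)D(w_i)+C'\jt^{2(k-i)-3}\cH(w_i)\Big)^{\frac12},
\]
with $C$ absolute. Insert these bounds into \eqref{dH} with $\Om=0$, using \eqref{H1} and \eqref{H2} for $\tilde F$ and $F$. After absorbing the terms $O(\al)\cD(w_k)$, we get
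\begin{multline*}
\frac d{dt}\cH(w_k)+c\cD(w_k)\les\jt^{-3}\cH(w_k)+\om(\tau)(b_k^2+p_k^2d_0^2+e^2)\\
+\sum_{1\le i<k}\jt^{2(k-i)}\big(\om(\tau)D(w_i)+\jt^{-3}\cH(w_i)\big).
\end{multline*}
Multiply by $\jt^{-2n}$ if $\cH=\cH_m$, and by $\jt^{2-2n}$ if $\cH=\cH_*$. Both factors are nonincreasing, so Gronwall's lemma gives \eqref{L2}.

Finally, apply (F3) and \eqref{local} to $w_k$ in the variables $(t,x)$. The localized terms have $\|\cdot\|_*\les d_k+p_kd_0+e$. The term $5w^4w_k$ is absorbed by \eqref{P1}, and the other quintic terms contribute $O(\iota\jt^k)$. This gives \eqref{L4}.
\end{proof}

\subsection{Existence and uniqueness}

\begin{lemma}\label{monot}
On the open set $\{t_1>T\}$, we have $\p_ab(t)=\|Q\|^2/\kappa+O(\al)$ for $t\le T$.
\end{lemma}

\begin{proof}
By density we may assume $\ga\in\cS$. Take $g=0$, $a'=1$, $k=1$ and $m=n=2$, and let $B=\sup|b_1|$. By Lemma \ref{lin} and \eqref{d0},
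\[
\int_0^T|\p_tb_1|\les\al(N+\Sigma),\qquad N\les1+B+\al\Sigma,\qquad\Sigma\les N+B+\al\Sigma .
\]
Hence $B+N+\Sigma\les1$, and $b_1(t)=b_1(0)+O(\al)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:1}(i)]
Fix $\ga\in\cB$ and let $I_T=\{a:t_1>T\}$. We claim that this open set is an interval. Let $a<a'$ belong to $I_T$. The function $t_1$ is lower semicontinuous, so it attains its minimum $T'$ on $[a,a']$. Suppose $T'\le T$. By Lemma \ref{monot} and continuity (or directly, if $T'=0$), $b(T')$ is nondecreasing on $[a,a']$. So $|b(T')|<b_*\jb{T'}^{-3/2}$ on all of $[a,a']$, a contradiction.

By Lemma \ref{monot} again, $|I_T|\les\al\jb T^{-3/2}$. Thus at most one value of $a$ has $t_1=\infty$. The disjoint open sets $\cO_\pm$ contain the data with $\pm a\ge\al/2$. By connectedness there is exactly one such value $A(\ga)$, and $\pm(a-A(\ga))>0$ corresponds to $\cO_\pm$. Lemma \ref{plateau} and Proposition \ref{after} conclude the proof.
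\end{proof}

\begin{lemma}\label{AT}
For each $T>0$ and $\ga\in\cB$, there is a unique $a=A_T(\ga)\in I_T$ such that $b(T)=0$. The function $A_T$ is smooth, and $A_T\to A$ uniformly on $\cB$. Put $A_\infty=A$. If $T\le\infty$, $a=A_T(\ga)$ and $\ga\in X_m$ with $m\ge2$, then on $[0,T)$, for $\om=x^m$ and $\tau=2K+s/4$,
\begin{equation}\label{decay}
|b|\les\cN,\qquad\cH+\int_0^T\jt^m(D+b^2)\,dt\les_m\|\ga\|_{X_m}^2 .
\end{equation}
\end{lemma}

\begin{proof}
The right endpoint of $I_T$ has a separation time $t'\le T$. Since $b(t')$ increases on $I_T$, it equals $+b_*\jb{t'}^{-3/2}$ at this endpoint. By \eqref{P2}, $b(T)>0$ for nearby $a\in I_T$. Likewise $b(T)<0$ near the left endpoint. Lemma \ref{monot} and the implicit function theorem give $A_T$, and $|A_T-A|\le|I_T|$.

Integrate \eqref{bs} backward from $T$ and use \eqref{mono} with $\om=1$:
\[
\sup_{[t,T)}|b|\les\int_t^T(D+b^2)\les\cN(t)+\al\sup_{[t,T)}|b| .
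\]
So $|b|\les\cN$. At $t=0$ this reads $|a|\les\|\ga\|^2+a^2$, whence $|A_T(\ga)|\les\|\ga\|^2$. Moreover $\tau^mb^4\les|b|^3\cH$, and \eqref{decay} follows from \eqref{mono} and Gronwall's lemma.
\end{proof}

For $T=\infty$, this proves the bound on $A$ in Theorem \ref{th:1}. By \eqref{decay}, \eqref{J} and \eqref{law}, we also get $|\la-\la_\infty|+|Z|\les\jt^{(1-m)/2}$. This is integrable when $m>3$, which proves Theorem \ref{th:1}(iii).

\subsection{Regularity}

\begin{proof}[Proof of Theorem \ref{th:1}(ii)]
Fix $m$. We show that the derivatives of $A_T$ of order $k\le m$ are bounded on bounded subsets of $\cB\cap X_m$, uniformly in $T$. This suffices. Indeed, $A_T$ converges uniformly, so interpolation along lines shows that its derivatives of order at most $m-1$ converge locally uniformly. The Lipschitz bounds then pass to the limit.

By density and polarization, it is enough to bound $a^{(k)}(0)=\kappa\|Q\|^{-2}b_k(0)$ for $a(\xi)=A_T(\ga+\xi g)$, where $\ga,g\in\cS$ and $\|\ga\|_{X_m}+\|g\|_{X_m}\les1$. Along this curve $b_k(T)=0$ for every $k$, and $(\mathrm H_0)$ holds by \eqref{decay}. We prove $(\mathrm H_k)$ for $1\le k\le m$ by induction.

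{\bf Step 1.} The first derivative. Let
\[
\|g\|_Y^2=\int_{-\infty}^0e^{2\beta x}g^2+\int_0^\infty(1+x)^2g^2,\qquad I=\int_0^T\jt|\p_tb_1| .
\]
Since $b_1(T)=0$, we have $\sup\jt|b_1|+\int_0^T|b_1|\le2I$. Lemma \ref{lin} for $N=N_1^{2,1}$ and $\Sigma=\Sigma_1^1$ gives, with \eqref{d0},
\[
I\les\al(N+\Sigma),\qquad N\les\|g\|_Y+I+\al\Sigma,\qquad\Sigma\les N+I+\al\Sigma .
\]
Thus $\sup|b_1|+N_1^{2,1}+\Sigma_1^1\les\|g\|_Y$, with an absolute constant. For later use we record the consequence
\begin{equation}\label{lip}
|A(\ga)-A(\ga')|\les\|\ga-\ga'\|_Y\qquad(\ga,\ga'\in\cB).
\end{equation}

{\bf Step 2.} The derivative of order $k\ge2$, with the weight $x^k$. Assume $(\mathrm H_i)$ for $i<k$. Consider any curve $a(\xi)$ which agrees with $A_T(\ga+\xi g)$ up to order $k-1$. Put
\[
M(t)=\sup_{[0,t]}|b_k|+N_k^{k,k}(t)+\Sigma_k^k(t),\qquad
\Theta(t')=\int_0^{t'}(d_0d_k+p_kd_0^2)+\Big(\int_0^{t'}\jt^{-k}p_k^2d_0^2\Big)^{\frac12}.
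\]
Integrating \eqref{L1} forward, and then using \eqref{L2} and \eqref{L3}, we get $M\les1+|b_k(0)|+\Theta$. On an interval $[t',t'']$ where $\int\jt^kd_0^2\le\epsilon^2\le1$, we have $\Theta(t'')\le\Theta(t')+C\epsilon M(t'')$. By $(\mathrm H_0)$, $[0,T]$ is a union of $O(\epsilon^{-2})$ such intervals. Taking $\epsilon$ small and iterating, we find
\begin{equation}\label{forward}
M(T)\les1+|b_k(0)| .
\end{equation}
Apply this first to the Taylor polynomial of degree $k-1$, whose derivative we denote by $\tilde b_k$. Since $\tilde b_k(0)=0$, we get $|\tilde b_k(T)|\les1$. For the true curve, the chain rule gives
\[
0=b_k(T)=\tilde b_k(T)+a^{(k)}(0)\,\p_ab(T).
\]
So $|a^{(k)}(0)|\les1$ by Lemma \ref{monot}, and \eqref{forward} gives $M(T)\les1$ for the true curve.

{\bf Step 3.} Recovering the weight $x^m$. Let $k\ge1$ and $m'=\max(k,2)$. Steps 1 and 2 bound $\sup|b_k|$, $N_k^{m',k}$ and $\Sigma_k^k$. Integrate \eqref{L1} backward from $T$, using $(\mathrm H_0)$ and the Cauchy--Schwarz inequality:
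\[
|b_k(t)|\les\jt^{k-\frac{m+m'}2}+\jt^{k-m}.
\]
Hence $\jt^{m-2k}b_k^2\les\jt^{-m'}$ is integrable. Now \eqref{L2} bounds $N_k^{m,k}$, and \eqref{L4} completes the proof of $(\mathrm H_k)$.
\end{proof}

\section{Optimality of the weight}\label{s5}

We prove Theorem \ref{th:2}. In the (Soliton) regime, $e^{-t\p_x^3}w_\infty\to0$ in $L^\infty$, so that
\begin{equation}\label{ME}
\|u_0\|^2=\|Q\|^2+\|w_\infty\|^2,\qquad E(u_0)=\tfrac12\|w_\infty'\|^2 .
\end{equation}

\subsection{A localized law for the scale}
Assume that $s^*=\infty$ and that $\la$ is bounded. Then $\eta$ is bounded in $H^1$ by \eqref{cons}. Constants may now depend on the solution. Let $\zeta$ be smooth, with $\zeta'\in C_c^\infty((1,2))$ and $\zeta=0$ on $[2,\infty)$. For $R\ge1$, put
\[
\zeta_R(s,y)=\zeta\Big(\frac{\si+\la y}R\Big),\qquad\psi=\varrho\zeta_R,\qquad\mu^R=\la^{\frac12}\big(\zeta(\si/R)+(\eta,\psi)\big).
\]
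Since $\p_s\zeta_R=(1+Z+\Om y)\p_y\zeta_R$, equation \eqref{eta} gives
\[
\la^{-\frac12}\frac d{ds}\big(\la^{\frac12}(\eta,\psi)\big)=(\eta,\psi_{yyy})+(V\eta+\cR(\eta),\psi_y)-\big(\eta,(1+Z+\Om y)\varrho'\zeta_R\big)+(\Om\La Q+ZQ',\psi).
\]
The terms in which $\zeta_R$ is differentiated are $O(\la/R)$. The other terms contain a factor in $\cY$, so replacing $\zeta_R$ by $\zeta(\si/R)$ in them costs $O(\la/R)$. As in \eqref{mus}, we obtain
\begin{equation}\label{muR}
\frac{d\mu^R}{ds}=\la^{\frac12}\Big[\zeta\Big(\frac\si R\Big)\Big(-\frac b2+O(D+b^2)\Big)+O\Big(\frac\la R\Big)\Big].
\end{equation}
When $\si=3R$, the function $\psi$ is supported in $y<0$, so $|\mu^R|\les\la^{1/2}$.

\subsection{Proof of Theorem \ref{th:2}}

(i) Assume (Blow up). Then $s^*=\infty$ by Lemma \ref{exit}. We have $\la\|u_x\|=\|Q'+\eta_y\|\gtrsim1$, and $\|u_x\|^2\les\la^{-2}+1$ by \eqref{cons}. So $\la\approx T_+-t$. Since $\si_t\approx\la^{-2}$, it follows that $\la\approx(1+\si)^{-1}$.

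Fix a nonzero $\zeta\ge0$ in $C_c^\infty((1,2))$. By \eqref{cons}, $-b\les\la^2+D+b^2$. Integrate \eqref{muR} until $\si=3R$, using \eqref{global} and $\la\,ds\approx d\si$. This gives $\mu^R(0)\ge-CR^{-1/2}$. As $\varrho$ converges exponentially to a positive limit at $+\infty$, we conclude that
\begin{equation}\label{nec}
\inf_{R\ge1}\Xi_R(u_0)>-\infty,\qquad\text{where }\ \Xi_R(f)=R^{\frac12}\int f(x)\zeta(x/R)\,dx .
\end{equation}
The function $f=\zeta(\cdot/R)$ has $\Xi_R(f)\approx R^{3/2}$, while its norm in $H^1\cap L^2(\mathbf 1_{x>0}Wdx)$ is $o(R^{3/2})$. So the norm of $\Xi_R$ tends to infinity. The closed sets $\{\inf_R\Xi_R\ge-n\}$ therefore contain no ball centered at a compactly supported function. They have empty interior, and \eqref{nec} defines a meagre set.

\smallskip
(ii) By \eqref{ME}, (Soliton) is impossible. By \eqref{cons}, $\kappa b\ge\la^2|E(u_0)|-C\|\eta\|_\loc^2$. With \eqref{global} and the mass identity, this shows that $\la$ is bounded and that $\|\eta\|^2\le C(\al+\delta^4)$ with $C$ absolute. So $s^*=\infty$ and (Exit) is impossible.

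If $u_0\in X_m$ with $m>1$, take $\om=x^m$ and the constant clock $\tau=K\sup\la$. Then $\cH$ is bounded by \eqref{mono}, and $\mu$ is bounded by \eqref{J}. By \eqref{law}, $\mu_s\le-c\la^{5/2}+C(D+b^2)$. Hence $\int\la^{5/2}ds<\infty$, and $T_+=\int\la^3ds<\infty$.

\smallskip
(iii) For the first claim we may assume $1<m\le2$. In the definition of $t_1$, replace $\frac32$ by $\frac{m+1}2$, which lies in $(1,m)$. Take $\om=x^m$ and $\al$ small depending on $m$. The proof of Lemma \ref{plateau} then applies with $\jt^{\pm m}$ in place of $\jt^{\pm2}$, and with $|J|\les\al\jt^{(1-m)/2}$. So $\cO_\pm$ are open, and connectedness gives a value of $a$ with $t_1=\infty$.

Now let $u_0\in X_1$ lead to (Soliton). Then $s^*=\infty$, and the asymptotics of $u$ together with $\|\eta\|<\delta$ give $\la\approx1$. By \eqref{global}, $\ell$ tends to $0$ along a sequence. So \eqref{law} and \eqref{mono} give
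\[
\sup_{[s,\infty)}|b|\les\int_s^\infty(D+|b|^3)\les\cN(s)+\sup_{[s,\infty)}|b|\int_s^\infty b^2 .
\]
Thus $|b|\les\cN$ for large $s$. Take $\om=x$ and $\tau=K\sup\la+\frac s2\inf\la$. By \eqref{mono} and Gronwall's lemma, $\cH$ is bounded and $\int sD\,ds<\infty$. Hence $|b|\les1/s$, and $\int|b|\les\int s(D+|b|^3)<\infty$.

Integrate \eqref{muR} until $\si=3R$, now with $\zeta=1$ on $(-\infty,1]$. We obtain
\[
\sup_{R\ge1}\Big|\int u_0(x)\varrho(x)\zeta(x/R)\,dx\Big|<\infty .
\]
This fails for any element of $X_1$ equal to $1/(x\log x)$ for large $x$. By the Banach--Steinhaus theorem, it holds only on a meagre set. \qed

\section{Dynamics in both time directions}\label{s6}

For $u=(1+a)Q+\ga\in\cO$, put $G(u)=a-A(\ga)$. This function is $C^{1,1}$ on $\cO$, and by \eqref{lip} it is Lipschitz for the norm of $Y$.

\begin{lemma}\label{kick}
Let $\mathcal U$ be an open neighborhood of $Q$ in $\cS$. Suppose that $u,\check u\in\cO$ and $G(u)=G(\check u)$ for all $u\in\mathcal U$. Then $dG(U_0)(U_0^3)'=0$ for every $U_0\in\mathcal U$ with $G(U_0)=0$.
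\end{lemma}

\begin{proof}
Let $U$ be the solution with data $U_0$, and put $W=5U^4$ and $\mathcal Pf=f_t+f_{xxx}+(Wf)_x$. For $N\to\infty$, set
\[
x_N=N^{\frac1{10}},\qquad t_N=\frac{2x_N}{3N^2},\qquad\vartheta=Nx+N^3t,\qquad\epsilon=N^{-M},
\]
where $M$ is large and fixed, depending on $\mathcal U$. We work on $[0,t_N]$.

{\bf Step 1.} A wave packet. Fix a real $\phi_0\in C_c^\infty((-1,1))$ with $\|\phi_0\|=1$. Let $\phi^{(0)}=\phi_0(x-x_N+3N^2t)$, and solve successively
\[
(\p_t-3N^2\p_x)\phi^{(j+1)}=-(3iN\p_x^2+\p_x^3+iNW)\phi^{(j)}-(W\phi^{(j)})_x,\qquad\phi^{(j+1)}(0)=0 .
\]
Each $\phi^{(j)}$ is supported in $|x-x_N+3N^2t|\le1$. All its $x$-derivatives are $O((Nt_N)^j)=O(N^{-9j/10})$, and each $t$-derivative costs at most a factor $N^2$. Let $\phi$ be a long enough partial sum of the $\phi^{(j)}$. Then $v=\operatorname{Re}(e^{i\vartheta}\phi)$ satisfies $\|(1+x_+)\mathcal Pv\|\les\epsilon N^{-1}$.

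{\bf Step 2.} The quadratic correction. We solve approximately
\[
\mathcal Pz=-10(U^3v^2)_x=-5(U^3|\phi|^2)_x-5\operatorname{Re}(e^{2i\vartheta}U^3\phi^2)_x .
\]
For the first term, take $z_1=-5\int_0^t(U^3|\phi|^2)_x\,dt'$. Both $z_1$ and the resulting error are $O(t_N)$ in $\cS$. The function $3N^2\int_0^{t_N}|\phi^{(0)}|^2dt$ equals $1$ for $|x|\le x_N-1$, and is bounded together with its derivatives. Since $N^3t_N^2\to0$,
\begin{equation}\label{z1}
N^2z_1(t_N)\to-\tfrac53(U_0^3)'\quad\text{in }\cS .
\end{equation}
The second term is nonresonant. Indeed $\mathcal P(e^{2i\vartheta}\psi)=e^{2i\vartheta}(-6iN^3+\mathcal P')\psi$, where $\mathcal P'$ costs at most a factor $N^2$ on our amplitudes. The source has amplitude $O(N)$. Two terms of the Neumann series thus give $z_2=\operatorname{Re}(e^{2i\vartheta}\psi)$, with $\psi=O(N^{-2})$ and an error of amplitude $O(N^{-1})$. Every term of $\psi$ and of this error is supported in the same strip as $\phi$, and contains $U^3$ or one of its derivatives as a factor. In particular $z_2(0)$ and $z_2(t_N)$ are $O(N^{-\infty})$ in $\cS$.

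Therefore $\tilde u=U+\epsilon v+\epsilon^2(z_1+z_2)$ solves \eqref{kdv} up to an error $O(\epsilon^2N^{-1})$ in $L^2((1+x_+)^2dx)$. The terms of order at least three in $\epsilon$ are included in this error because $M$ is large.

{\bf Step 3.} Conclusion. By the choice of $M$, $\tilde u(0)\in\mathcal U$ for large $N$. The functions $\check v(0)$ and $v(t_N)$ are supported near $-x_N$, so they are $O(N^{-\infty})$ in $Y$. The hypothesis and \eqref{lip} thus give $G(\tilde u(0))=O(N^{-\infty})$.

Let $u$ be the solution with data $\tilde u(0)-G(\tilde u(0))Q$. It is in the (Soliton) regime. Both $u$ and $\tilde u$ are bounded in $H^2$ on $[0,t_N]$. So, up to the error above, $f=u-\tilde u$ solves $f_t+f_{xxx}+(qf)_x=0$ with $q$ bounded in $W^{1,\infty}$. The $L^2$ estimate with a smooth nondecreasing weight $\approx(1+x_+)^2$ gives
\[
\|(1+x_+)f(t_N)\|\les t_N\epsilon^2N^{-1}=o(\epsilon^2N^{-2}).
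\]
By interpolation with $H^2$, $u(t_N)\to U_0$ in $X_2$. Hence $u(t_N)$ and $U(t_N)$ belong to $\cO$. Both lead to (Soliton), so $G$ vanishes at both. By \eqref{lip},
\[
G\big(U(t_N)+\epsilon^2z_1(t_N)\big)-G\big(U(t_N)\big)=o(\epsilon^2N^{-2}).
\]
Since $G$ is $C^1$, the lemma follows from \eqref{z1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:3}]
We claim that every neighborhood of $0$ in $\cS$ contains some $\ga\perp Q$ with $A(\ga)\ne A(\check\ga)$. Suppose not. Then Lemma \ref{kick} applies in some $\mathcal U$.

Let $U^\xi$ solve $\p_\xi U=(U^3)_x$ with $U^0=Q$. By the method of characteristics, this is a smooth curve in $\cS$ for small $\xi$, and $\|U^\xi\|=\|Q\|$. Put $g(\xi)=G(U^\xi)$. Apply the lemma at $U^\xi-g(\xi)Q$. Since $dG$ is Lipschitz, we get $|g'|\les|g|$, and hence $g\equiv0$. So $U^\xi$ leads to (Soliton). By \eqref{ME}, $w_\infty=0$ and $E(U^\xi)=0$, and then $U^\xi\in\mathcal Q$ by (F4). Differentiating at $\xi=0$ gives $(Q^3)'\in\operatorname{span}(Q',\La Q)$, which is false. This proves the claim.

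Exchanging $\ga$ and $\check\ga$ if necessary, assume $A(\ga)<A(\check\ga)$. As $a$ increases through these two values, the pair (past, future) of $(1+a)Q+\ga$ is successively
\begin{gather*}
\text{(Exit, Exit)},\quad\text{(Exit, Soliton)},\quad\text{(Exit, Blow up)},\\
\text{(Soliton, Blow up)},\quad\text{(Blow up, Blow up)}.
\end{gather*}
Reflection gives three more pairs. The pair (Soliton, Soliton) is given by $(1+A(\ga))Q+\ga$ for any small even $\ga\perp Q$. Since $|A(\ga)|\les\|\ga\|^2$, all these data can be taken arbitrarily close to $Q$ in $\cS$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ka} T. Kato, On the Cauchy problem for the (generalized) Korteweg--de Vries equation, in \emph{Studies in applied mathematics}, Academic Press, 1983, 93--128.

\bibitem{KPV} C. E. Kenig, G. Ponce and L. Vega, Well-posedness and scattering results for the generalized Korteweg--de Vries equation via the contraction principle, \emph{Comm. Pure Appl. Math.} 46 (1993), 527--620.

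\bibitem{KPV2} C. E. Kenig, G. Ponce and L. Vega, On the concentration of blow up solutions for the generalized KdV equation critical in $L^2$, \emph{Contemp. Math.} 263 (2000), 131--156.

\bibitem{Ma} N. Manatova, Full range of infinite point blow-up exponents for the critical generalized KdV equation, arXiv:2511.13538.

\bibitem{MM1} Y. Martel and F. Merle, A Liouville theorem for the critical generalized Korteweg--de Vries equation, \emph{J. Math. Pures Appl.} 79 (2000), 339--425.

\bibitem{MM2} Y. Martel and F. Merle, Blow up in finite time and dynamics of blow up solutions for the $L^2$-critical generalized KdV equation, \emph{J. Amer. Math. Soc.} 15 (2002), 617--664.

\bibitem{MMNR} Y. Martel, F. Merle, K. Nakanishi and P. Rapha\"el, Codimension one threshold manifold for the critical gKdV equation, \emph{Comm. Math. Phys.} 342 (2016), 1075--1106; arXiv:1502.04594.

\bibitem{MMR1} Y. Martel, F. Merle and P. Rapha\"el, Blow up for the critical generalized Korteweg--de Vries equation. I: Dynamics near the soliton, \emph{Acta Math.} 212 (2014), 59--140.

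\bibitem{MMR3} Y. Martel, F. Merle and P. Rapha\"el, Blow up for the critical gKdV equation III: exotic regimes, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) 14 (2015), 575--631.

\bibitem{MP1} Y. Martel and D. Pilod, Finite point blowup for the critical generalized Korteweg--de Vries equation, arXiv:2107.00268.

\bibitem{MP2} Y. Martel and D. Pilod, Continuum of finite point blowup rates for the critical generalized Korteweg--de Vries equation, arXiv:2601.20801.

\bibitem{MT} T. Mizumachi and N. Tzvetkov, $L^2$-stability of solitary waves for the KdV equation via Pego and Weinstein's method, arXiv:1403.5321.

\bibitem{NS} K. Nakanishi and W. Schlag, Global dynamics above the ground state energy for the focusing nonlinear Klein--Gordon equation, \emph{J. Differential Equations} 250 (2011), 2299--2333.

\bibitem{PW} R. L. Pego and M. I. Weinstein, Asymptotic stability of solitary waves, \emph{Comm. Math. Phys.} 164 (1994), 305--349.

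\bibitem{W} M. I. Weinstein, Nonlinear Schr\"odinger equations and sharp interpolation estimates, \emph{Comm. Math. Phys.} 87 (1983), 567--576.

\end{thebibliography}

\end{document}
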